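\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\ca}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\qc}{q_{\mathrm{cr}}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[A transonic Hodge theorem]{A nonlinear Hodge theorem\\ for transonic flow on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1970, Sibner and Sibner proved that a compact Riemannian manifold carries a steady irrotational compressible flow with prescribed periods, as long as the flow stays subsonic. We solve the existence problem beyond the sonic value in dimension two. For a polytropic gas with $1<\gamma\le3$ on any compact oriented surface, with or without boundary, a cohomology class contains an entropy solution if and only if its comass is at most the cavitation speed. All jumps of such a solution are compressive, and its density is not identically zero when the comass is below this threshold. Nothing is assumed about stagnation, cavitation, or the flow angle. The proof combines a cancellation at the vacuum, found by Chen, Giron, and Schulz for supersonic flow, with a dissipation estimate obtained from the total curvature of the equipotential lines, and with a reduction of Young measures that are unbounded in the angle.
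\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The nonlinear Hodge problem asks for a steady irrotational gas flow with prescribed periods. Given a compact oriented Riemannian surface $(\Sigma,g)$ and a class $\ca\in H^1(\Sigma;\R)$, one seeks a velocity $1$-form $\omega$ such that
\begin{equation}\label{eq:hodge}
d\omega=0,\qquad d\big(w\,\rho(|\omega|)\ast\omega\big)=0,\qquad [\omega]=\ca .
\end{equation}
The weight $w>0$ is the thickness of the fluid layer, and $w=1$ in the classical problem. The density obeys the Bernoulli law
\begin{equation}\label{eq:bern}
\rho(q)=(1-q^2)^{\beta},\qquad \beta=\frac1{\gamma-1},
\end{equation}
normalized so that the \emph{cavitation speed} is $1$. System \eqref{eq:hodge} is elliptic where $|\omega|<\qc:=\sqrt{(\gamma-1)/(\gamma+1)}$ and hyperbolic where $\qc<|\omega|<1$. If $\rho$ and $w$ are constant, Hodge's theorem gives a solution in every class.

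Confirming a conjecture of Bers, Sibner and Sibner \cite{SS70} proved, in every dimension, that the class $t\ca$ contains a unique subsonic flow for $t$ below a critical value. The maximal speed tends to the sonic speed as $t$ approaches that value. Beyond it, they constructed symmetric transonic flows on a torus of revolution \cite{SS79}. We know of no existence theorem beyond the critical value on a general surface.

The size of the gap is measured by the \emph{comass}
\[
\|\ca\|:=\inf\big\{\|\alpha\|_{L^\infty}:\ d\alpha=0,\ [\alpha]=\ca\big\}.
\]
Every solution forces $\|\ca\|\le1$, while subsonic flows reach only classes with $\|\ca\|\le\qc$. For air, $\qc\approx0.41$.

For plane flows, Morawetz \cite{M85,M95} proposed to construct transonic solutions by vanishing viscosity and compensated compactness; see \cite{C24} for a survey and \cite{FN} for another conditional approach. Her framework assumes that the approximate solutions satisfy three uniform bounds:
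\begin{enumerate}
\item[(i)] they stay away from stagnation;
\item[(ii)] they stay away from cavitation;
\item[(iii)] their flow angle is bounded.
\end{enumerate}
Chen, Slemrod, and Wang \cite{CSW} obtained (ii) from invariant regions when $\gamma<3$. Sonic limits of subsonic flows were treated in \cite{CDSW,HWW}. Chen, Giron, and Schulz \cite{CGS} removed (ii) for supersonic flow with $\gamma=3$, where invariant regions give (i) and (iii). These bounds are not available for \eqref{eq:hodge}. On a closed surface of genus at least two, every continuous $1$-form vanishes somewhere, there is no global angle, and there are no boundary data to generate an invariant region.

We prove that the necessary condition $\|\ca\|\le1$ is also sufficient, for all $1<\gamma\le3$.

Our starting point is the key observation of \cite{CGS}. The entropies that are \emph{singular} at the vacuum still have controlled dissipation, because of the cancellation $\rho H_\nu+H_{\theta\theta}\to0$ for their generators $H$. We need this because the entropies that are regular at stagnation, which go back to Chaplygin \cite{Ch}, are in general singular at the vacuum. Three further ingredients replace (i) and (iii).

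First, our approximate velocities are exactly closed, and their local potentials have no local maxima. The multivalued term in the entropy of Osher, Hafez, and Whitlow \cite{OHW} is the curvature of the equipotential lines, and the theorem of turning tangents bounds its integral from below. This gives a local dissipation estimate that needs no angle function. Integrating curvature over level sets is a familiar device in geometry \cite{HI}. Test functions built from the potential appear in \cite{DOW} for the Burgers equation.

Second, we join the stagnation points in pairs by streamlines of bounded weighted length, in the spirit of the minimal connections of \cite{BCL}. An angle function exists off these cuts, so entropies of non-integer frequency become available.

Third, we reduce Young measures with unbounded angle. The commutation relation itself yields exponential moments. It then extends to exponentially growing Lax entropies, of the kind used by DiPerna \cite{DP}, and a Pl\"ucker identity finishes the reduction. On the vacuum circle the problem becomes the eikonal one of \cite{DKMO,RS}.

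The main theorems are stated in \S\ref{sec:main}. We construct the entropies in \S\ref{sec:ent} and prove the compactness framework in \S\ref{sec:cc}. The viscous solutions are built and estimated in \S\ref{sec:visc}, and we pass to the limit in \S\ref{sec:exist}.

\smallskip\noindent\emph{Notation.}
For $b,c\in\R^2$ we write $b^\perp=(-b_2,b_1)$ and $b\wedge c=b^\perp\cdot c$, extended bilinearly to $\mathbb C^2$. The angle between $b$ and $c$ is $\angle(b,c)\in[0,\pi]$, and $e(\theta)=(\cos\theta,\sin\theta)$. We use the operator norm for Hessians. A \emph{coordinate disc} is a round disc whose closure lies in a conformal chart. In such a disc, $\nabla$, $\dv$, and $\Delta$ are Euclidean. We set $\D=q\,\frac{d}{dq}$.

\section{The Nonlinear Hodge Problem and Main Theorems}\label{sec:main}

\subsection{Problem setup}
Let $\Sigma$ be a compact connected oriented surface with a smooth conformal structure and a smooth, possibly empty, boundary. In conformal charts $g=\sigma^2|dx|^2$. We assume that $\sigma$ and $w$ are positive and Lipschitz, and that $1<\gamma\le3$. Define
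\[
M^2:=-\frac{\D\rho}{\rho}=\frac{2\beta q^2}{1-q^2},\qquad
\mu:=\sqrt{1+M^2},\qquad
N(q):=\int_{\qc}^q\frac{ds}{s\rho(s)} .
\]
Here $M$ is the Mach number. The function $q\rho N$ extends continuously by zero to $q=0$ and $q=1$. The restriction $\gamma\le3$ is used only through the bound
\begin{equation}\label{eq:gamma}
\rho\mu\,(1+N)\le C\qquad\text{on }[\qc,1).
\end{equation}

\begin{definition}[Entropy Solutions]\label{def}
Let $\Sigma$ be closed. A measurable $1$-form $\omega$ with $q:=|\omega|\le1$ is an \emph{entropy solution} if the following hold.
\begin{enumerate}
\item[(i)] The equations in \eqref{eq:hodge} hold in the sense of distributions.
\item[(ii)] In each coordinate disc, write $\omega=-dR$. There is a constant $C$ such that, whenever $S$ is smooth and $\zeta:=(R-S)_+$ has compact support in the disc,
\begin{equation}\label{eq:E}
\begin{aligned}
\int_{\{\zeta>0\}}\Big((1-\rho N)\nabla R\cdot(\nabla R-\nabla S)&-\angle(\nabla R,\nabla S)\,|\nabla R\wedge\nabla S|\Big)dx\\
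&\le\int\big(C+|D^2S|\big)\zeta\,dx .
\end{aligned}
\end{equation}
\end{enumerate}
If $\partial\Sigma\neq\emptyset$, we call $\omega$ an entropy solution if its even extension to the double of $\Sigma$ is one. This includes the slip condition on $\partial\Sigma$.
\end{definition}

In the plane, the entropy inequality of \cite{OHW,CSW,CGS} reads
\[
\dv\big((1-\rho N)\nabla R-\theta\nabla R^\perp\big)\ge0,
\]
where $\theta$ is the angle of $\nabla R$. Condition \eqref{eq:E} is, up to lower-order terms, this inequality tested with $\zeta$, with the angle measured from $\nabla S$. In this form it needs no global angle function.

\subsection{Main theorems}

\begin{theorem}[Transonic Hodge Theorem]\label{thm:main}
A class $\ca\in H^1(\Sigma;\R)$ contains an entropy solution if and only if $\|\ca\|\le1$.
\end{theorem}

When $\|\ca\|>\qc$, every solution is supersonic on a set of positive measure. The next theorem shows that \eqref{eq:E} excludes expansion shocks. It also excludes the trivial weak solutions with $|\omega|=1$ almost everywhere, which carry no gas.

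\begin{theorem}[Shocks and Vacuum]\label{thm:prop}
Let $\omega$ be an entropy solution in the class $\ca$.
\begin{enumerate}
\item[(i)] At every approximate jump point of $\omega$, with traces $\omega^\pm$ and normal $n$ pointing to the $+$ side, $(\omega^+-\omega^-)(n)<0$. In particular, if mass crosses the jump, the density is larger downstream.
\item[(ii)] If $\|\ca\|<1$, then $\rho(|\omega|)>0$ on a set of positive measure.
\end{enumerate}
\end{theorem}

We make no claim about uniqueness, about $\gamma>3$, or about higher dimensions.

To state the compactness framework, put $V=q\,e(\theta)$ for $(q,\theta)\in\mathcal S:=(0,1]\times\R$. For $\re\xi>-1$, let $(F_\xi,\Gamma_\xi)$ be the solution of
\begin{equation}\label{eq:ode}
\D F=\xi\Gamma,\qquad \D\Gamma=-M^2\Gamma+\xi(1-M^2)F
\end{equation}
given by Proposition \ref{prop:chap}, and set
\begin{equation}\label{eq:Q}
Q_\xi(q,\theta):=e^{i\xi\theta}\big(F_\xi V^\perp+i\Gamma_\xi V\big).
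\end{equation}
This is the Loewner--Morawetz entropy pair with generator $H=e^{i\xi\theta}F_\xi/(i\xi)$.

\begin{theorem}[Compensated Compactness Framework]\label{thm:cc}
Let $U\subset\R^2$ be a disc and let $(q_j,\theta_j):U\to\mathcal S$ be measurable. Assume that, for each compact $I\subset[2,\infty)$, the set
\[
\{\dv Q_\xi(q_j,\theta_j):\ j\ge1,\ \xi\in I\}
\]
is pre-compact in $H^{-1}_{\rm loc}(U)$. Then a subsequence of $q_je(\theta_j)$ converges almost everywhere.
\end{theorem}

\subsection{Connections with other flow problems}
Theorem \ref{thm:main} covers periodic channels, and bounded plane domains with prescribed circulations around the holes.

It also covers flow in a Lipschitz force potential $W$. There the density is $(B-W-\frac12|\omega|^2)^\beta$, with a Bernoulli constant $B>\max W$. Replacing $g$ by $2(B-W)g$ and $w$ by $(B-W)^\beta w$ gives \eqref{eq:hodge}. Hence an entropy solution exists exactly when the class contains a closed form with $\frac12|\alpha|^2+W\le B$. For $\gamma=2$, this is steady irrotational shallow water flow over topography.

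\section{Entropy Structure}\label{sec:ent}

This section establishes three properties of the entropies \eqref{eq:Q}. The first contains the cancellation at the vacuum.

\begin{prop}[Chaplygin Entropies]\label{prop:chap}
For $\re\xi>-1$, system \eqref{eq:ode} has a solution
\[
F_\xi=q^\xi(1+q^2\tilde F_\xi),\qquad \Gamma_\xi=q^\xi(1+q^2\tilde\Gamma_\xi),
\]
where $\tilde F_\xi,\tilde\Gamma_\xi\in C[0,1]$ are analytic in $\xi$ and real for real $\xi$. Moreover, $F_0=1$, $\Gamma_0=\rho$, and $\Gamma_\xi(1)=-\xi F_\xi(1)$. For $C^1$ functions $(q,\theta)$ with $0<q<1$,
\begin{equation}\label{eq:mult}
\dv Q_\xi=A\dv V^\perp+B\dv(\rho V),
\end{equation}
where $A=e^{i\xi\theta}(F_\xi+\xi\Gamma_\xi)$ and $B=ie^{i\xi\theta}(\xi F_\xi+\Gamma_\xi)/\rho$. Locally uniformly for $\xi\in[2,\infty)$,
\begin{equation}\label{eq:multb}
\begin{gathered}
|Q_\xi|\lesssim q^3,\qquad |A|+|A_\theta|\lesssim q^2,\qquad |A_q|\lesssim q\mu,\\
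|B|+|B_\theta|\lesssim \frac{q^2}{\rho\mu},\qquad |B_q|\lesssim\frac q\rho .
\end{gathered}
\end{equation}
\end{prop}

For $\xi=s-i\lambda$ with $s,\lambda\in\R$, we have
\begin{equation}\label{eq:h}
Q_\xi\wedge\overline{Q_\xi}=2i\,q^2e^{2\lambda\theta}h_\xi(q),\qquad h_\xi:=\re\big(F_\xi\overline{\Gamma_\xi}\big).
\end{equation}

\begin{prop}[Positive Combinations]\label{prop:pos}
For each $\lambda_0\in\R$, there are finitely many $s_l\ge2$ and $c_l\in\R$ such that $\sum_lc_lh_{s_l-i\lambda}\ge q^4$ on $(0,1]$, for all $\lambda$ near $\lambda_0$.
\end{prop}

Let $k(q):=\int_0^q\sqrt{(M^2-1)_+}\,\frac{ds}{s}$, which is bounded, and let $z:=\theta-i\log q$.

\begin{prop}[Lax Entropies]\label{prop:lax}
Fix $q_0\in[\qc,1)$ and $\delta>0$. For $\lambda\ge1$, there are real vector fields $P,P^\flat$, in the span of $Q_{-i\lambda}$, $\partial_\xi Q_{-i\lambda}$, and their conjugates, such that:
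\begin{enumerate}
\item[(i)] $|P|+|P^\flat|\lesssim q(1+|z|)\,e^{\lambda(\theta+|k(q)-k(q_0)|+\delta)}$.
\item[(ii)] $P\wedge P^\flat=q^2e^{2\lambda\theta}W(q)$ with $W\ge0$. If $q_1\in(0,1]$, and either $q_0=\qc$ or $q_1<q_0$, then $W\gtrsim e^{2\lambda(|k(q_1)-k(q_0)|-\delta)}$ near $q_1$.
\end{enumerate}
The constants and the neighborhood of $q_1$ are independent of $\lambda$. The same holds with $Q_{i\lambda}$ in place of $Q_{-i\lambda}$, and $-\theta$ in place of $\theta$ in the exponents.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:chap}]
Put $F_\xi=q^\xi\sum_{m\ge0}b_mq^{2m}$ and $\Gamma_\xi=\xi^{-1}\D F_\xi$. Then \eqref{eq:ode} holds if $b_0=1$ and
\[
(m+1)(m+1+\xi)\,b_{m+1}=\big(m^2+(\xi-\beta)m-\tfrac12\beta\xi(\xi+1)\big)b_m .
\]
Thus $b_1=-\beta\xi/2$. For $m\ge1$, $b_m/\xi$ is analytic and $O(m^{-\beta-2})$, locally uniformly in $\xi$. This gives the stated form, and the values at $\xi=0$ follow from \eqref{eq:ode}.

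A computation with \eqref{eq:ode} gives $dQ_\xi=A\,dV^\perp+B\,d(\rho V)$ as functions of $(q,\theta)$, which is \eqref{eq:mult}. It also gives
\[
\D(F+\xi\Gamma)=\xi(1-M^2)(\xi F+\Gamma),\qquad
\D\Big(\frac{\xi F+\Gamma}{\rho}\Big)=\frac{\xi(F+\xi\Gamma)}{\rho}.
\]
By the second identity, $\xi F+\Gamma=O(\rho(1+N))$ as $q\to1$. In particular, $\Gamma_\xi(1)=-\xi F_\xi(1)$. The two identities and \eqref{eq:gamma} yield \eqref{eq:multb}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pos}]
Write $h^s=h_{s-i\lambda_0}$. By Proposition \ref{prop:chap}, $h^s=q^{2s}(1+q^2\tilde h^s)$, where $\tilde h^s\in C[0,1]$ extends analytically to $\re s>-1$. By continuity in $\lambda$, it suffices to find a combination of the functions $h^s/q^4$, $s\ge2$, that is positive on $[0,1]$.

If there is none, the Hahn--Banach theorem gives a probability measure $m$ on $[0,1]$ that annihilates all of them. Letting $s\downarrow2$ shows that $m(\{0\})=0$. Put $m'=q^{-4}m$. For $s>2$,
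\[
\int q^{2s}\,dm'=-\int q^{2s+2}\,\tilde h^s\,dm'.
\]
Let $s_0$ be the abscissa of convergence of the left side. The right side is analytic for $\re s>\max\{s_0-1,-1\}$. By Landau's theorem \cite[Ch.~II]{W}, the Laplace transform of a positive measure is singular at its abscissa of convergence. Hence $s_0\le-1$, and $\int h^s\,dm'=0$ for all $s>-1$.

By \eqref{eq:ode}, $\D h^0=-M^2h^0$, so
\begin{equation}\label{eq:wr}
h_{-i\lambda_0}=\rho .
\end{equation}
Thus $m'$ is concentrated at $q=1$. There $h^s=-s|F_{s-i\lambda_0}(1)|^2$. By analyticity, $F_\xi(1)=0$ for all $\xi$, which contradicts $F_0=1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lax}]
We argue in three steps.

\smallskip\noindent
1. \emph{Construction.} The pair $(F_{-i\lambda},-i\Gamma_{-i\lambda})$ solves the real system
\begin{equation}\label{eq:real}
\D F=\lambda G,\qquad \D G=-M^2G+\lambda(M^2-1)F .
\end{equation}
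Its real and imaginary parts are independent, by \eqref{eq:wr}. So for every real solution, $e^{\lambda\theta}(FV^\perp-GV)$ is a combination of $Q_{-i\lambda}$ and its conjugate.

Let $P$ and $\tilde P$ correspond to the data $(1,-\sqrt{M^2-1})$ and $(0,\rho)$ at $q_0$. Put $P^\flat=\partial_\lambda P+\tilde P$. With $(F,G)$ the solution defining $P$,
\[
W=\rho(1+Z),\qquad Z:=(F\partial_\lambda G-G\partial_\lambda F)/\rho .
\]
Let $d\tau=\rho\,dq/q$ and $K=(M^2-1)/\rho^2$. Then $\D K=(2+\beta^{-1})M^4/\rho^2>0$, and
\[
Z_\tau=KF^2-(G/\rho)^2,\qquad Z_{\tau\tau}=K_\tau F^2 .
\]
Both $Z$ and $Z_\tau$ vanish at $q_0$. Hence $Z$ is nonnegative and convex in $\tau$.

\smallskip\noindent
2. \emph{Lower bounds.} We have $F_{\tau\tau}=\lambda^2KF$. If $q_0=\qc$, then $F$ increases on $[\qc,1)$. If $q_0>\qc$, then $F$ decreases on $[\qc,q_0]$. In either case, fix $q'$ in the interior of this interval. Comparison with $\cosh$ on each piece of a fine partition between $q_0$ and $q'$ gives
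\[
F(q')\gtrsim e^{\lambda(|k(q')-k(q_0)|-\delta/2)} .
\]

Let $q_0=\qc$. If $q_1\le\qc$, use $W\ge\rho$. If $q_1>\qc$, take $q'$ slightly below $q_1$. Then
\[
W\ge F(q')^2\,\rho\int_{q'}^q\big(K-K(q')\big)\,d\tau\gtrsim F(q')^2\qquad\text{near }q_1 .
\]
This includes $q_1=1$, since $\D(1/\rho)=M^2/\rho$.

If $q_0>\qc$ and $q_1<q_0$, take $q'$ slightly above $\max\{q_1,\qc\}$. Integrating $Z_{\tau\tau}=K_\tau F^2$ backward from $q_0$ gives $W\gtrsim F(q')^2$ near $q_1$. This proves (ii).

\smallskip\noindent
3. \emph{Upper bounds.} Fix $q$. We estimate a solution of \eqref{eq:real} with fixed data at $q_0$, for a complex parameter $\lambda'$ with $|\lambda'-\lambda|\le(1+|\log q|)^{-1}$.

Fix $q_2\in(q_0,1)$. On $(0,q_2]$, put $m=\max\{|1-M^2|^{1/2},\delta\}$ and $E=m^2|F|^2+|G|^2$. Then
\[
|\D\log E|\le\frac{2|\D m|}{m}+2M^2+\lambda\,\frac{m^2+M^2-1}{m}+2|\lambda'-\lambda|\,m .
\]
The coefficient of $\lambda$ equals $2\sqrt{(M^2-1)_+}$ where $|1-M^2|\ge\delta^2$, and is at most $2\delta$ elsewhere. The other terms have bounded integrals against $ds/s$ between $q_0$ and $\min\{q,q_2\}$.

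On $[q_2,1)$, put $\Lambda=\lambda+1$. Then
\[
\D|F|\le\Lambda|G|,\qquad \D|G|\le-M^2|G|+\Lambda(M^2-1)|F| .
\]
This cooperative system has the supersolution $e^{\Lambda k}\big(1,\min\{\sqrt{M^2-1},\Lambda\}\big)$.

Together these bounds give $|F|+|G|\lesssim e^{\lambda(|k(q)-k(q_0)|+C\delta)}$. Cauchy's estimate in $\lambda'$ bounds the $\lambda$-derivatives, and (i) follows after renaming $\delta$. The last assertion follows from the symmetry $(F,G,\lambda)\mapsto(F,-G,-\lambda)$.
\end{proof}

\section{Compensated Compactness Framework}\label{sec:cc}

Theorem \ref{thm:cc} rests on the following reduction. We write $\av{\cdot}$ for integration against $\nu$.

\begin{prop}[Reduction]\label{prop:red}
Let $\nu$ be a positive measure on $\mathcal S$ with $0<\nu(\mathcal S)\le1$. Assume that
\begin{equation}\label{eq:comm}
\av{Q\wedge\tilde Q}=\av{Q}\wedge\av{\tilde Q}
\end{equation}
for all $Q,\tilde Q\in\{Q_\xi,\overline{Q_\xi}:\xi\ge2\}$. Then $\nu$ is a unit Dirac mass.
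\end{prop}

\begin{proof}
We argue in three steps.

\smallskip\noindent
1. \emph{Exponential moments.} Call $\lambda\in\R$ \emph{good} if $q^3e^{\lambda\theta}\in L^2(\nu)$ and \eqref{eq:comm} holds for the entropies with $\xi\in-i\lambda+[2,\infty)$ and their conjugates. We claim that each $\lambda_0$ has a neighborhood, and a number $\delta>0$, such that
\begin{equation}\label{eq:mom}
q^3e^{\lambda\theta+\delta|z|}\in L^2(\nu)\qquad\text{for every good $\lambda$ in that neighborhood.}
\end{equation}

Take $s_l,c_l$ from Proposition \ref{prop:pos}, and write
\[
Q_{s_l+t-i\lambda}=q^3e^{\lambda\theta+itz}\,Y_l(t;q,\theta).
\]
The functions $Y_l$ are analytic in $|t|\le1$ and uniformly bounded. By \eqref{eq:h},
\[
\frac1{2i}\sum_lc_l\,Y_l(0)\wedge\overline{Y_l(0)}\ge1 .
\]
Let $G_l$ be the $n$-th forward difference of $Q_{s_l+t-i\lambda}$ at $t=0$, with step $\eta\le1/(2n)$, divided by $n!\,\eta^n$. Set
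\[
u_n=\frac{q^3e^{\lambda\theta}}{n!}\Big(\frac{e^{i\eta z}-1}{\eta}\Big)^n,\qquad
v_n=q^3e^{\lambda\theta}\sum_{m=1}^n\frac{2^m|z|^{n-m}}{(n-m)!}.
\]
Since $\operatorname{Im}z\ge0$, we have $|e^{i\eta z}-1|\le\min\{2,\eta|z|\}$. In particular, $u_n\in L^2(\nu)$. The discrete Leibniz rule and Cauchy's estimates give $|G_l-u_nY_l(0)|\le Cv_n$, with $C$ independent of $n$.

Let $a_n:=\|q^3e^{\lambda\theta}z^n\|_{L^2(\nu)}/n!$, and assume inductively that $a_0,\dots,a_{n-1}$ are finite. Apply \eqref{eq:comm} to $G_l$ and $\overline{G_l}$, multiply by $c_l$, and sum. This gives
\[
\|u_n\|_{L^2}\le C\|v_n\|_{L^2}+C\|u_n\|_{L^1}.
\]
Moreover, for any $L>0$,
\[
\|u_n\|_{L^1}\le\nu(|z|>L)^{1/2}\|u_n\|_{L^2}+a_0L^n/n! .
\]
Choose $L$ large enough to absorb the first term, and let $\eta\to0$. Fatou's lemma gives
\[
a_n\le C\sum_{m=1}^n2^ma_{n-m}+Ca_0L^n/n!,
\]
with $C$ independent of $n$, $L$, and $\lambda$. Hence $\sum a_n\delta^n<\infty$ for $\delta<1/(2+2C)$. This proves \eqref{eq:mom}.

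By \eqref{eq:mom}, $\xi\mapsto Q_\xi\in L^2(\nu)$ is analytic in a neighborhood of $-i\lambda+[2,\infty)$ of locally uniform width. Relation \eqref{eq:comm} extends there by the identity theorem. So the set of good $\lambda$ is open and closed. It contains $0$, and therefore equals $\R$.

By H\"older's inequality, $q^{1/2}e^{\lambda\theta}\in L^2(\nu)$ for all $\lambda$. Thus $Q_\xi\in L^2(\nu)$ is analytic for $\re\xi>-\frac12$. Relation \eqref{eq:comm} holds for all these entropies, their $\xi$-derivatives, and their conjugates.

\smallskip\noindent
2. \emph{Measures that charge $\{q<1\}$.} Write $\Omega(Q,\tilde Q)=\av{Q\wedge\tilde Q}$. By \eqref{eq:comm} and the Pl\"ucker identity for four plane vectors, any four of these entropies satisfy
\begin{equation}\label{eq:pl}
\Omega_{12}\Omega_{34}=\Omega_{13}\Omega_{24}-\Omega_{14}\Omega_{23}.
\end{equation}
Let $(q_1,\theta_1),(q_2,\theta_2)\in\supp\nu$ with $q_2<1$, and write $k_i=k(q_i)$. Given $\delta>0$, choose $q_0\in(\max\{q_2,\qc\},1)$ with $k(1)-k_0<\delta$.

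As the first two entropies, take $P,P^\flat$ from Proposition \ref{prop:lax}, based at $\qc$. As the last two, take the pair with exponent $-\lambda\theta$, based at $q_0$. Then
\[
\Omega_{12}\gtrsim e^{2\lambda(\theta_1+k_1-2\delta)},\qquad
\Omega_{34}\gtrsim e^{2\lambda(-\theta_2+k_0-k_2-2\delta)} .
\]
In the four mixed terms, the factors $e^{\pm\lambda\theta}$ cancel, and $k+|k-k_0|\le k_0+2\delta$. So each mixed term is $O(e^{\lambda(k_0+4\delta)})$.

Let $\lambda\to\infty$ in \eqref{eq:pl}, and then $\delta\to0$. This gives $\theta_1+k_1\le\theta_2+k_2$. Reversing the sign of $\theta$, we obtain
\[
|\theta_1-\theta_2|\le k_2-k_1 .
\]
In particular $q_1<1$, so the two points may be exchanged. Hence $\theta$ and $k$ are constant on $\supp\nu$.

If $k>0$, the support is a point. If $k=0$, then $q\le\qc$ on the support, and \eqref{eq:comm} for $Q_0$ and $\overline{Q_0}$ reads $\av{\rho q^2}=\av{\rho q}\av q$. Since $\rho q$ is strictly increasing on $(0,\qc]$ and $\nu(\mathcal S)\le1$, Chebyshev's inequality shows that the support is again a point.

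\smallskip\noindent
3. \emph{Measures on the vacuum.} Suppose that $q=1$ on $\supp\nu$. There, for small real $\lambda$, $Q_{-i\lambda}$ is a nonzero multiple of $e^{\lambda\theta}(V^\perp-\lambda V)$. The wedge product of two such fields is $(\lambda'-\lambda)e^{(\lambda+\lambda')\theta}$.

Apply \eqref{eq:pl} with the exponents $\lambda,2\lambda,-\lambda,-2\lambda$. With $t=\lambda(\theta-\theta')$, we obtain
\[
0=\iint(\cosh3t-9\cosh t+8)\,d\nu\,d\nu=4\iint(\cosh t-1)^2(\cosh t+2)\,d\nu\,d\nu .
\]
So the support is a point in this case too.

Finally, \eqref{eq:comm} and Proposition \ref{prop:pos} show that the mass of the point equals its square. Hence it is $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cc}]
Pass to a subsequence for which $V_j=q_je(\theta_j)$ generates a Young measure. Let $E$ be the set where this measure is not a Dirac mass, and suppose that $|E|>0$. We use the div-curl lemma \cite{T}: the wedge product is weakly continuous on bounded vector fields whose divergences are pre-compact in $H^{-1}_{\rm loc}$.

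\smallskip\noindent
1. \emph{The angles concentrate.} Suppose that there are $\delta>0$ and $c_j\in2\pi\mathbb Z$ such that, along a subsequence,
\[
\big|\{x\in E:\ q_j\ge\delta,\ |\theta_j-c_j|\le2\pi\}\big|\ge\delta .
\]
Let $\nu_x$ be the sub-probability Young measure of $(q_j,\theta_j-c_j)$, defined by testing with $C_0(\mathcal S)$. It is nonzero on a subset of $E$ of positive measure.

For $\psi\in C_c^\infty(2,\infty)$, the entropy $\int\psi(\xi)Q_\xi\,d\xi$ belongs to $C_0(\mathcal S)$, by the Riemann--Lebesgue lemma. Also $Q_\xi(q,\theta-c_j)=e^{-i\xi c_j}Q_\xi(q,\theta)$. So the div-curl lemma gives \eqref{eq:comm} for these averaged entropies, for almost every $x$. Letting $\psi$ concentrate gives the hypothesis of Proposition \ref{prop:red}. Hence $\nu_x$ is a unit Dirac mass wherever it is nonzero, which contradicts the definition of $E$.

\smallskip\noindent
2. \emph{The angles spread.} Otherwise, for all $\delta,L>0$,
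\[
\sup_{c\in\R}\big|\{x\in E:\ q_j\ge\delta,\ |\theta_j-c|\le L\}\big|\to0 .
\]
Let $0\le\psi\in C_c^\infty(2,\infty)$. The kernel $\int\psi\,Q_\xi(q,\theta)\cdot\overline{Q_\xi(q',\theta')}\,d\xi$ is bounded, and it is small when $qq'$ is small or $|\theta-\theta'|$ is large. Therefore, for every bounded $\phi$,
\[
\int\psi(\xi)\Big|\int_E\phi\,Q_\xi(q_j,\theta_j)\,dx\Big|^2d\xi\to0 .
\]
Along a subsequence, $Q_\xi(q_j,\theta_j)\rightharpoonup0$ on $E$ for almost every $\xi>2$. The div-curl lemma and \eqref{eq:h} give $\int_Eq_j^2h_\xi(q_j)\,dx\to0$ for these $\xi$, and then for all $\xi\ge2$ by equicontinuity. By Proposition \ref{prop:pos}, $V_j\to0$ in measure on $E$. This is again a contradiction.
\end{proof}

\section{Viscous Approximate Solutions and Uniform Estimates}\label{sec:visc}

In this section $\Sigma$ is closed, $g$ and $w$ are smooth, and $0<\|\ca\|<1$. Fix a smooth closed form $\alpha$ in the class $-\ca$, with $\max|\alpha|<1$. Define
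\[
y(q):=\rho(q)+\int_q^1\frac{\rho(s)}s\,ds,\qquad\text{so that}\qquad \D y=-\rho\mu^2 .
\]
This is a decreasing bijection from $(0,1)$ onto $(0,\infty)$. It satisfies $\rho\le y$ and $0\le d\rho/dy\le1$. Also $y\sim\rho$ as $q\to1$, and $y\sim|\log q|$ as $q\to0$.

We seek functions $\varphi$ and $q$ such that, with $\eta=\alpha+d\varphi$,
\begin{equation}\label{eq:visc}
\eps\dv_g\eta+|\eta|^2=q^2,\qquad \dv_g\big(w(\rho(q)\eta+\eps\,dy(q))\big)=0 .
\end{equation}
The approximate velocity is $-\eta$. In a coordinate disc, write $\eta=dR$ and $p=|\nabla R|/\sigma$. Then \eqref{eq:visc} becomes
\begin{equation}\label{eq:loc}
\eps\Delta R=\sigma^2(q^2-p^2),\qquad \dv(wJ)=0,\qquad J:=\rho\nabla R+\eps\nabla y .
\end{equation}
In particular, $\Delta R>0$ at every critical point of $R$. So $R$ has no local maxima, and its critical set is a null set. Off this set, define
\[
V:=q\frac{\nabla R}{|\nabla R|},\qquad \kappa:=\dv\frac{\nabla R}{|\nabla R|},\qquad \K:=|\nabla R|\,\kappa .
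\]
Note that $|\K|\le|D^2R|$.

The results of this section are the next three propositions. Their constants depend only on the charts, on $\gamma$, and on the Lipschitz norms and lower bounds of $\sigma$ and $w$. They do not depend on $\eps$ or $\alpha$.

\begin{prop}[Existence]\label{prop:ex}
For all sufficiently small $\eps>0$, system \eqref{eq:visc} has a smooth solution with $0<q<1$. In each coordinate disc,
\begin{equation}\label{eq:pt}
|\nabla R|\lesssim1,\qquad \eps|\nabla y|\lesssim y .
\end{equation}
\end{prop}

\begin{prop}[Main Dissipation Estimate]\label{prop:diss}
In each coordinate disc,
\begin{equation}\label{eq:diss}
\eps\int\big(|D^2R|^2+\mu^2|\nabla q|^2\big)\,dx\lesssim1 ,
\end{equation}
and both $\nabla R-\sigma V$ and $\eps\nabla y$ tend to $0$ in $L^2$ as $\eps\to0$. If $\zeta\ge0$ has compact support in the disc and bounded Lipschitz norm, then
\begin{equation}\label{eq:up}
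\int\zeta\K\,dx\le-\int(1-\rho N)\,\sigma V\cdot\nabla\zeta\,dx+C\int\zeta\,dx+o(1).
\end{equation}
\end{prop}

\begin{prop}[Compactness of Entropy Dissipation Measures]\label{prop:H}
Every point lies in a coordinate disc $U_0$, independent of $\eps$, on which $V=q\,e(\theta)$ for a measurable real function $\theta$ with the following property. Along any sequence $\eps_j\to0$, the functions $(q_j,\theta_j)$ satisfy the hypothesis of Theorem \ref{thm:cc}.
\end{prop}

\subsection{Existence and pointwise bounds}
We use the Harnack inequality and the interior estimates for linear elliptic equations \cite[Chs.~8--9]{GT}.

\begin{proof}[Proof of Proposition \ref{prop:ex}]
We argue in two steps.

\smallskip\noindent
1. \emph{Fixed point.} Given a continuous $q$ with values in $(0,1)$, consider
\[
\eps\dv_g\eta+|\eta|^2=q^2+c .
\]
For $e^{\varphi/\eps}$, this is a linear principal eigenvalue problem. So it has a unique solution $(\eta,c)$, which depends continuously on $q$. Both $c$ and $\eta$ are bounded independently of $q$.

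The maximum principle, applied to $\varphi$, gives
\[
c\le\max\big(\eps\dv_g\alpha+|\alpha|^2-q^2\big).
\]
Integration gives $c\,|\Sigma|=\int|\eta|^2-\int q^2$, and $\int|\eta|^2$ is bounded below because $\ca\neq0$. Hence, for small $\eps$, we have $c<0$ if $q$ is uniformly close to $1$, and $c>0$ if $q$ is uniformly close to $0$.

For continuous $0\le b\le1$, the equation $\dv_g(w(\eps\,dY+bY\eta))=0$ has a unique solution of mean $1$, by the Fredholm alternative. This solution is positive. It satisfies $L^{-1}\le Y\le L$ and a H\"older bound, where $L$ depends on $\eps$ but not on $b$ or $q$.

Now take a continuous $\bar Y$ with $L^{-1}\le\bar Y\le L$, and a number $m\in[m_0,m_1]$. Define $q$ by $y(q)=m\bar Y$, and put $b=\rho(q)/y(q)$. Map $(\bar Y,m)$ to $(Y,m')$, where $m'$ is the point of $[m_0,m_1]$ nearest to $m-c$. Schauder's theorem gives a fixed point.

At a fixed point, $c>0$ forces $m=m_0$, and $c<0$ forces $m=m_1$. Both are impossible if $m_0$ is small and $m_1$ is large. So $c=0$, and \eqref{eq:visc} holds. The solution is smooth by elliptic regularity.

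\smallskip\noindent
2. \emph{Pointwise bounds.} The function $\psi=e^{R/\eps}$ is positive and solves $\eps^2\Delta\psi=\sigma^2q^2\psi$. The Harnack inequality and the gradient estimate on discs of radius $\eps$ give $\eps|\nabla\psi|\lesssim\psi$. This is the first bound in \eqref{eq:pt}, and it implies $\eps|\Delta R|\lesssim1$. Next,
\[
\eps\Delta y+\Big(\frac{d\rho}{dy}\nabla R+\eps\nabla\log w\Big)\cdot\nabla y+\frac\rho y\big(\Delta R+\nabla R\cdot\nabla\log w\big)\,y=0 .
\]
At scale $\eps$, this equation has bounded coefficients. The same argument gives the second bound.
\end{proof}

\subsection{Total curvature and the dissipation estimate}

\begin{lemma}[Curvature Inequality]\label{lem:GB}
Let $R$ and $S$ be smooth in a disc, with $\Delta R>0$ at the critical points of $R$. Assume that $\zeta=(R-S)_+$ has compact support. Let $n(s)$ be the number of closed components of $\{R=s\}$ contained in $\{\zeta>1\}$. Then
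\[
\int\zeta\K\,dx\ge2\pi\int n(s)\,ds-\int_{\{\zeta>0\}}\angle(\nabla R,\nabla S)\,|\nabla R\wedge\nabla S|\,dx-\int|D^2S|\,\zeta\,dx .
\]
\end{lemma}

\begin{proof}
By the coarea formula,
\[
\int\zeta\K\,dx=\int_0^\infty\!\!\int_\R\Big(\int_{\{R=s\}\cap\{\zeta>t\}}\kappa\,d\ell\Big)\,ds\,dt .
\]
By Sard's theorem, for almost every $(s,t)$ the curves $\{R=s\}$ and $\{S=s-t\}$ are regular and transversal in $\supp\zeta$. The set $E=\{R>s,\ S<s-t\}$ has compact closure, and $\partial E$ consists of simple closed piecewise smooth curves. The inner integral runs over the part of $\partial E$ on which $R=s$.

A closed component of $\{R=s\}$ has $R<s$ on its inner side, because $R$ has no local maxima. So it contributes $2\pi$.

Every other component of $\partial E$ that meets $\{R=s\}$ has at least two corners, with exterior angles $\pi-\angle(\nabla R,\nabla S)$. Its total turning is at most $2\pi$. Writing $\kappa_S$ for the curvature of the level curves of $S$, we obtain on this component
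\[
\int_{\{R=s\}}\kappa\,d\ell\ge-\int_{\{S=s-t\}}|\kappa_S|\,d\ell-\sum_{\text{corners}}\angle(\nabla R,\nabla S).
\]
Sum over the components and integrate in $(s,t)$. The area formula for the map $(R,S)$ turns the corner terms into the second term of the lemma. The coarea formula and $|\kappa_S||\nabla S|\le|D^2S|$ give the third.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:diss}]
We argue in three steps.

\smallskip\noindent
1. \emph{Entropy identity.} Put $\hat q=\max\{q,\eps\}$ and $\hat N=N(\hat q)$, and define
\[
Y:=\big(1+\log(\hat q/p)\big)\nabla R-\hat NJ .
\]
We use $\Delta R=\K+\nabla R\cdot\nabla\log|\nabla R|$ and $J\cdot\nabla\hat N=\nabla R\cdot\nabla\log\hat q-\eps\mu^2|\nabla\log\hat q|^2$. These give
\begin{equation}\label{eq:id}
\begin{gathered}
\dv Y=\K+\mathcal D+\nabla R\cdot\nabla\log\sigma+\hat NJ\cdot\nabla\log w,\\
\mathcal D:=\Delta R\,\log(\hat q/p)+\eps\mu^2|\nabla\log\hat q|^2 .
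\end{gathered}
\end{equation}
Near a critical point, some $\partial_iR$ has nonzero gradient, so $\log p$ is locally integrable. Regularizing $p$ then shows that \eqref{eq:id} holds in distributions across the critical set.

By \eqref{eq:loc} and the boundedness of $p$,
\begin{equation}\label{eq:D}
\mathcal D\ge c\,\eps\big(|\Delta R|^2+\mu^2|\nabla\log\hat q|^2\big)-C\eps .
\end{equation}
Indeed, $\Delta R\log(\hat q/p)\gtrsim\eps^{-1}(\hat q^2-p^2)^2$ unless $p,q<\eps$. In that remaining case, $\Delta R\log(\hat q/p)\ge-C\eps$ and $|\Delta R|\lesssim\eps$.

\smallskip\noindent
2. \emph{Error terms.} Let
\[
T:=1+\eps\int_\Sigma\big(|\dv_g\eta|^2+\mu^2|d\log\hat q|^2\big).
\]
Since $|p-q|^2\le|p^2-q^2|$, we have $\|p-q\|_{L^2}\lesssim(\eps T)^{1/4}$. Testing the second equation in \eqref{eq:visc} with $(y-y(\eps))_+$ gives
\[
\eps\|\nabla y\|_{L^2(q<\eps)}\lesssim\|p\|_{L^2(q<\eps)}\lesssim(\eps T)^{1/4}.
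\]
On $\{q>\eps\}$, we have $|\nabla y|=\rho\mu^2|\nabla\log\hat q|$. By \eqref{eq:gamma}, $\rho\mu(1+|\hat N|)\lesssim|\log\eps|$. Finally, $p|\log(\hat q/p)|\lesssim|\log\eps|\,|p-\hat q|$.

It follows that the four quantities
\[
\nabla R-\sigma V,\qquad \eps\nabla y,\qquad \hat NJ-\rho N\sigma V,\qquad Y-(1-\rho N)\sigma V
\]
are $O(\eps^{1/4}|\log\eps|\,T^{1/2})$ in $L^2$. Testing \eqref{eq:id} with $\zeta$, we obtain
\begin{equation}\label{eq:up2}
\int\zeta(\K+\mathcal D)\le-\int(1-\rho N)\,\sigma V\cdot\nabla\zeta+C\int\zeta+o(1)\,T^{1/2}.
\end{equation}

\smallskip\noindent
3. \emph{Closing the estimate.} Let $U_0$ be a small coordinate disc with center $x_0$ and radius $r$, and take
\begin{equation}\label{eq:S}
S=R(x_0)+L\big(|x-x_0|^2-2r^2\big).
\end{equation}
By \eqref{eq:pt}, we can fix $L$ so large that $\zeta=(R-S)_+$ exceeds $2$ on $U_0$ and has compact support in the concentric disc of radius $2r$.

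Lemma \ref{lem:GB} gives $\int\zeta\K\ge-C$. Cover $\Sigma$ by finitely many such discs, and sum \eqref{eq:up2}. By \eqref{eq:D}, this gives $T\le C+o(1)T^{1/2}$. Hence $T$ is bounded, and the convergence statements and \eqref{eq:up} follow.

The interior $H^2$ estimate bounds $\eps\int|D^2R|^2$. On $\{q<\eps\}$ we have $|\nabla q|\lesssim\eps|\nabla y|$. This completes the proof of \eqref{eq:diss}.
\end{proof}

\subsection{An angle function and $H^{-1}$-compactness}
Let $U_0$ and $\zeta$ be as in \eqref{eq:S}, and let $U_1\supset\supp\zeta$ be the concentric disc of radius $2r$.

\begin{lemma}[Angle Function]\label{lem:cut}
There is $\theta\in BV_{\rm loc}(U_0\cap\{p>0\})$ with $V=q\,e(\theta)$, whose jump set $\mathcal J$ satisfies $\int_{\mathcal J}p\,d\mathcal H^1\lesssim1$.
\end{lemma}

\begin{proof}
We argue in two steps.

\smallskip\noindent
1. \emph{Cuts.} Let $U_2$ be a slightly larger concentric disc than $U_1$. Choose a smooth convex function $h\ge0$ that vanishes on $U_1$, such that the gradient of
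\[
\hat R:=\eps\log(e^{R/\eps}+h)
\]
points outward on $\partial U_2$. Then $\hat R=R$ on $U_1$. Since $e^{\hat R/\eps}$ is strictly subharmonic, $\Delta\hat R>0$ at the critical points of $\hat R$.

Approximate $\hat R$ in $C^2$ by Morse functions $R_m$. For large $m$, they have the same two properties, and so they have no local maxima. By \cite{Sm}, we can choose a metric close to the Euclidean one for which the gradient flow of $R_m$ has no saddle connections.

Form a graph whose vertices are the minima of $R_m$ and whose edges are the descending curves of its saddles. This graph is homotopy equivalent to $U_2$, so it is a tree. Choose a root. From every other minimum, cut along the trajectory leading to the first saddle on the way to the root. From the root, cut along a trajectory that reaches $\partial U_2$.

Each critical point is an endpoint of exactly one cut. Minima have index $1$ and saddles have index $-1$. Hence $\nabla R_m$ has degree zero on every loop that avoids the cuts, and it has a continuous angle $\theta_m$ off the cuts. This angle jumps by $2\pi$ across them.

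\smallskip\noindent
2. \emph{Length of the cuts.} For regular $s$, each component of $\{R_m<s\}$ contains one more minimum than saddles. So at most one cut leaves it. The number of cuts crossing the level $s$ inside $U_0$ is therefore at most the number of components of $\{R_m<s\}\cap U_0$. This in turn is at most
\[
n_m(s)+\#\big(\{R_m=s\}\cap\partial U_0\big)+1,
\]
where $n_m$ is the function in Lemma \ref{lem:GB} for $R_m$ and $S$.

The second term has bounded integral in $s$, by \eqref{eq:pt}. By dominated convergence,
\[
\int_{U_1}(R_m-S)_+\,\K[R_m]\to\int\zeta\K,
\]
and the limit is bounded above by \eqref{eq:up}. So Lemma \ref{lem:GB} gives $\int n_m\,ds\lesssim1$ for large $m$. The cuts are gradient lines, and the range of $R_m$ on $U_0$ has bounded length. Hence the integral of $|\nabla R_m|$ over the cuts in $U_0$ is bounded.

Thus $D\theta_m$ is bounded as a measure on compact subsets of $U_0\cap\{p>0\}$. Subtract a multiple of $2\pi$ on each component of this set. A subsequence then converges in $L^1_{\rm loc}$ to an angle $\theta$ of $\nabla R$. Locally, $\theta$ differs from a smooth angle by a $2\pi\mathbb Z$-valued $BV$ function. Lower semicontinuity of the total variation gives the bound.
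\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:H}]
Let $\theta$ be given by Lemma \ref{lem:cut}, and let $\xi$ range over a compact subset of $[2,\infty)$. Put
\[
Z:=V-\frac{\nabla R}\sigma,\qquad
\hat Q:=Q_\xi-AZ^\perp-B\Big(\rho Z-\frac{\eps\nabla y}\sigma\Big),\qquad
\chi:=\chi_0(p/q).
\]
Here $\chi_0$ is smooth, vanishes on $[0,\frac14]$, and equals $1$ on $[\frac12,\infty)$.

By \eqref{eq:loc}, $|Z|\lesssim\eps|\Delta R|/q$. By \eqref{eq:multb} and \eqref{eq:pt},
\[
\eps|B||\nabla y|\lesssim\min\{q,\ \eps q\mu|\nabla q|\},\qquad |B||J|\lesssim|B|\,y\lesssim q .
\]
In particular, $|\hat Q|\lesssim q$.

For any smooth branch of the angle, \eqref{eq:mult} and \eqref{eq:loc} give
\[
\dv\hat Q=-Z^\perp\cdot\nabla A-\Big(\rho Z-\frac{\eps\nabla y}\sigma\Big)\cdot\nabla B+O(1).
\]
On $\supp\chi$ we have $|\nabla\theta|\lesssim|D^2R|/q$. Using \eqref{eq:multb} and $|\nabla y|=\rho\mu^2|\nabla q|/q$, we find
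\[
\chi\,|\dv\hat Q|\lesssim1+\eps\big(|D^2R|^2+\mu^2|\nabla q|^2\big).
\]

On $\{p\le q/2\}$, which contains $\supp\nabla\chi$, we have $q^2\lesssim\eps|\Delta R|$ and $|\hat Q|\lesssim q^3+\eps q\mu|\nabla q|$. Also $|\nabla\chi|\lesssim(1+|D^2R|+|\nabla q|)/q$. So $|\hat Q\cdot\nabla\chi|$ obeys the same bound.

Across $\mathcal J$, the jump of $\chi\hat Q$ is $O(\chi q)=O(p)$. By \eqref{eq:diss} and Lemma \ref{lem:cut}, $\dv(\chi\hat Q)$ is therefore a measure on $U_0$ of uniformly bounded mass. It is also bounded in $W^{-1,\infty}$. By Murat's lemma \cite{Mu}, it lies in a compact subset of $H^{-1}_{\rm loc}$.

Finally,
\[
|\chi\hat Q-Q_\xi|\lesssim\eps\big(|\Delta R|+\mu|\nabla q|\big),
\]
which is $O(\sqrt\eps)$ in $L^2$. For each fixed $\eps$, the map $\xi\mapsto Q_\xi(q,\theta)\in L^2(U_0)$ is continuous. The proposition follows.
\end{proof}

\section{Existence and Properties of Entropy Solutions}\label{sec:exist}

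\begin{proof}[Proof of Theorem \ref{thm:main}]
The condition $\|\ca\|\le1$ is necessary by the definition of the comass. If $\ca=0$, take $\omega=0$. So assume that $0<\|\ca\|\le1$. We argue in three steps.

\smallskip\noindent
1. \emph{Convergence.} Let $\Sigma$ be closed, and put $\ca_j=\frac j{j+1}\ca$. Choose smooth conformal metrics $g_j\to g$ and smooth weights $w_j\to w$, converging uniformly and with bounded Lipschitz norms. We arrange that $\ca_j$ has $g_j$-comass less than $1$. By mollifying a potential, we find a smooth form $\alpha_j$ in the class $-\ca_j$ with $\max|\alpha_j|_{g_j}<1$.

Proposition \ref{prop:ex} gives solutions $(\eta_j,q_j)$ of \eqref{eq:visc} with $\eps_j\to0$. Apply Propositions \ref{prop:diss}--\ref{prop:H} and Theorem \ref{thm:cc} on a finite cover of $\Sigma$. Along a subsequence, $-\eta_j\to\omega$ and $q_j\to|\omega|\le1$, boundedly and almost everywhere.

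The limit is closed and belongs to $\ca$. Since $\eps_j\,dy(q_j)\to0$ in $L^2$, it satisfies the mass equation in \eqref{eq:hodge}.

\smallskip\noindent
2. \emph{Entropy inequality.} In a coordinate disc, normalize the potentials so that $R_j\to R$ uniformly. Let $S$ be as in Definition \ref{def}, and let $t>0$. For large $j$, the function $\zeta_j=(R_j-S-t)_+$ has compact support. Combine Lemma \ref{lem:GB} with \eqref{eq:up} for $\zeta_j$, and let $j\to\infty$ and then $t\to0$.

The integrand on the left of \eqref{eq:E} is bounded and continuous in $\nabla R$. It vanishes where $\nabla R=\nabla S$, and hence almost everywhere on each level set of $R-S$. So dominated convergence gives \eqref{eq:E}.

\smallskip\noindent
3. \emph{Surfaces with boundary.} The double of $\Sigma$ has a smooth conformal structure, and the even extensions of $g$ and $w$ are Lipschitz. The pull-back of $\ca$ under the folding map has the same comass as $\ca$.

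Choose $g_j$, $w_j$, and $\alpha_j$ invariant under the reflection. The linear problems in the proof of Proposition \ref{prop:ex} have unique solutions, so the fixed point can be found among invariant functions. The limit is then an invariant entropy solution on the double. Its restriction to $\Sigma$ belongs to $\ca$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prop}]
By doubling, we may assume that $\Sigma$ is closed. In both parts we use a chart centered at the point under study, with $\sigma(0)=1$.

\smallskip\noindent
1. \emph{Jumps are compressive.} Take $n=e_1$. The rescalings $(R(rx)-R(0))/r$ converge as $r\to0$, locally uniformly and in $W^{1,1}_{\rm loc}$. Their limit $R_0$ has gradient $(u^\pm,v)$ on $\{\pm x_1>0\}$. The mass equation gives $\rho^+u^+=\rho^-u^-=:m$. We must show that $u^+>u^-$.

Suppose that $u^+<u^-$. Choose $u\in(u^+,u^-)$ with $u\neq0$, and put
\[
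S=ux_1+vx_2+|x|^2-t .
\]
Rescaling \eqref{eq:E} and letting $r\to0$ gives \eqref{eq:E} for $R_0$ and $S$, with $C=0$.

Now let $t\to0$. On $\{\zeta>0\}$ we have $\zeta\le t$ and $\nabla S\to(u,v)$. The two halves of this set have areas asymptotically proportional to $1/|u^\pm-u|$. With $q^2=s^2+v^2$, we obtain
\[
0\ge\Big[(1-\rho N)s\Big]_{s=u^+}^{s=u^-}-\int_{u^+}^{u^-}\frac{v^2}{q^2}\,ds
=\int_{u^+}^{u^-}\frac{s\,(\rho s-m)}{\rho q^2}\,ds .
\]
If $m=0$, the integrand is $s^2/q^2$. If $m>0$, then $u^\pm>0$, and $\rho s>m$ between them, because $s\mapsto\rho s$ is strictly log-concave for $s>0$. The case $m<0$ is symmetric. In every case the integral is positive, which is a contradiction.

Hence $u^+>u^-$, which is the assertion since $\omega=-dR$. If $m>0$, the gas flows from the $+$ side to the $-$ side, and $u^+>u^->0$ gives $\rho^->\rho^+$. The case $m<0$ is symmetric.

\smallskip\noindent
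2. \emph{The gas is present.} Suppose that $\|\ca\|<1$ and $|\omega|=1$ almost everywhere. Write $-\omega=\alpha+d\varphi$, where $\alpha$ is smooth and $|\alpha|<1$. Center the chart at a maximum point of $\varphi$, and rotate it so that $\alpha(0)=c\,dx_1$ with $0\le c<1$. Take
\[
S=R-\varphi+\varphi(0)+|x|^2-t,
\]
which is smooth. Then $0\le\zeta\le t$, and $\{\zeta>0\}$ is a nonempty open subset of $\{|x|<\sqrt t\}$.

Let $\vartheta=\angle(\nabla R,e_1)$, and let a bar denote the average over $\{\zeta>0\}$. Since $\int\nabla\zeta=0$, we have $\overline{\cos\vartheta}=c+o(1)$ as $t\to0$. Then \eqref{eq:E} gives
\[
1-c^2-c\,\overline{\vartheta\sin\vartheta}\le o(1).
\]
On $[0,\pi]$, the function $\vartheta\sin\vartheta$ is a concave function of $\cos\vartheta$. Write $c=\cos\vartheta_0$ with $\vartheta_0\in(0,\frac\pi2]$. Jensen's inequality yields
\[
\sin\vartheta_0\,(\sin\vartheta_0-\vartheta_0\cos\vartheta_0)\le0,
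\]
which is false. This completes the proof.
\end{proof}

\end{document}
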